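\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\pt}{\mathrm{pt}}

\title{Homotopy actions of finite groups on spheres\\ via stable elements}
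\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the homotopy actions of an arbitrary finite group on a $p$-complete sphere of arbitrary dimension. The invariants are a monotone Borel--Smith function and an orientation character. They are subject to one explicit condition at the Sylow normaliser, which is vacuous for $p=2$. This settles a realisation question of Grodal and Smith. As applications, we determine exactly which fixed point dimensions occur in Smith theory for actions on finite-dimensional homotopy spheres, and we classify $p$-complete spherical fibrations over the classifying spaces of connected compact Lie groups.
\end{abstract}

\section{Introduction}

A homotopy action of a finite group $G$ on a sphere is a map $BG\to B\Aut(S^{n-1})$, or equivalently a spherical fibration over $BG$. The unit sphere $S(V)$ of a real representation is an example. There are many others, among them Swan's free actions of groups with periodic cohomology \cite{swan} and the homotopy representations of tom Dieck and Petrie \cite{tdp}. Their basic invariant is a \emph{dimension function}, which records the dimensions of the fixed point spheres.

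After stabilisation, asking which dimension functions occur amounts to computing a Picard group. For invertible $G$-spectra this was studied in \cite{tdp} and \cite{bauer}, and Krause \cite{krause} describes such spectra by gluing data in stable module categories. Miller \cite{miller} classifies the invertible complexes of $p$-permutation modules. These results do not say what happens on a sphere of a given dimension. There the gluing data have to be maps of spaces, and every unstable homotopy group of the sphere can contribute an obstruction.

In this paper, we solve the unstable problem for all finite groups and in all dimensions. Fix a prime $p$ and a Sylow $p$-subgroup $S\subseteq G$. A \emph{$G$-sphere} $X$ is a homotopy action of $G$ on a $p$-completed sphere $S^{n-1}_p$, where $n\geq 0$ and $S^{-1}=\emptyset$. The action on reduced mod $p$ homology gives an \emph{orientation character} $w_X\colon G\to\F_p^\times$. For each $p$-subgroup $Q$ one has
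\[
X^{hQ}\simeq S_p^{f_X(Q)-1}
\]
for some integer $f_X(Q)\geq 0$.

The function $f=f_X$ is a \emph{monotone Borel--Smith function}. This means that it is nonnegative and invariant under conjugation, that $f(Q)\geq f(R)$ for $Q\subseteq R$, and that the following hold for $p$-subgroups $Q\trianglelefteq R$.
\begin{enumerate}
\item If $R/Q\cong C_p\times C_p$, with subgroups $Q_i/Q$ of order $p$, then
\[
f(Q)-f(R)=\sum_i\big(f(Q_i)-f(R)\big).
\]
\item If $R/Q$ is cyclic of odd prime order or of order $4$, and $Q'/Q$ is its subgroup of order $p$, then $f(Q)-f(Q')$ is even. If $R/Q$ is quaternion of order $8$, the corresponding difference is divisible by $4$.
\end{enumerate}

Such a function determines a character of the normaliser of each $p$-subgroup $P$. For odd $p$, choose for each maximal subgroup $H\subset P$ a homomorphism $x_H\colon P\to\F_p$ with kernel $H$, and put
\[
e_P=\prod_H x_H^{(f(H)-f(P))/2}\in\Sym(\Hom(P,\F_p)).
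\]
Let $P=P_0\supset P_1\supset\cdots$ be the Frattini series. An automorphism $\alpha$ of $P$ which preserves $f$ satisfies $\alpha^*e_{P_i}=a_ie_{P_i}$ for scalars $a_i$, and we set
\[
\delta_P(\alpha)=\prod_i a_i\in\F_p^\times.
\]
For $g\in N_G(P)$ we write $\delta_P(g)$ for the value on $x\mapsto gxg^{-1}$. For $p=2$ we set $\delta_P=1$.

\begin{theorem}
\label{thm:main}
The assignment $X\mapsto(f_X,w_X)$ is a bijection from equivalence classes of $G$-spheres to pairs $(f,w)$, consisting of a monotone Borel--Smith function and a homomorphism $w\colon G\to\F_p^\times$, such that for all $g\in N_G(S)$
\begin{equation}
\label{eq:condition}
w(g)=\delta_S(g)\ \text{ if } f(S)=0,\qquad w(g)=\pm\delta_S(g)\ \text{ if } f(S)=1.
\end{equation}
There is no condition if $f(S)\geq 2$.
\end{theorem}

Thus for $p=2$, $G$-spheres are the same as monotone Borel--Smith functions. For odd $p$, the functions $f+2$ and $(p-1)f$ are always realised. Assembling the primes gives an exact converse to Smith theory for spheres.

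\begin{theorem}
\label{thm:integral}
Let $n\geq 3$, let $w\colon G\to\{\pm1\}$ be a homomorphism, and let $f$ be a function on the subgroups of prime power order with $f(e)=n$. The following are equivalent.
\begin{enumerate}
\item Some homotopy action of $G$ on $S^{n-1}$ has orientation character $w$, and its $p$-completions have dimension functions given by $f$.
\item Some finite-dimensional $G$-CW complex $K\simeq S^{n-1}$ has orientation character $w$, and $K^Q$ is a mod $p$ homology $(f(Q)-1)$-sphere for all $p$ and all $p$-subgroups $Q$.
\item At each prime, $f$ is a monotone Borel--Smith function and \eqref{eq:condition} holds. Moreover, $w(g)=(-1)^{n-f(\langle g\rangle)}$ for all $g$ of $2$-power order.
\end{enumerate}
In this case $(\Z/|G|)^\times/\{\pm1\}$ acts transitively on the equivalence classes of actions in (1). Each of them has a model as in (2) with isotropy groups of prime power order.
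\end{theorem}

If $f$ vanishes on all nontrivial subgroups, this is the finite-dimensional form of Swan's theorem. We do not address the further obstruction to making $K$ finite.

Grodal and Smith asked whether every monotone Borel--Smith function is realised by a perfect complex over the category $\Orb_p(G)$ of orbits with $p$-group isotropy. The question is recorded in the recent survey \cite{hy}. The answer turns out to depend on whether the complex is required to be augmented, as the chains on a space are.

\begin{theorem}
\label{thm:perfect}
For every monotone Borel--Smith function $f$ there is a perfect complex $C$ of $\F_p\Orb_p(G)$-modules such that each $C(G/Q)$ has one-dimensional homology, lying in degree $f(Q)$.

A nonnegatively graded, augmented perfect complex with one-dimensional reduced homology in degrees $f(Q)-1$ exists whenever $p=2$ or $f(S)>0$. For $G=SU_3(3)$ and $p=3$ there is an $f$ for which no such complex exists.
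\end{theorem}

The proofs follow the inductive scheme of \cite{krause}. We add one isotropy group at a time, pass to its Weyl group, and look for stable gluing data over a Sylow subgroup. What makes this work for spaces is a stable element formula for cohomology \emph{relative to the singular set}, which holds even though the singular set changes on passage to a subgroup. We use it to build the next fixed point sphere as a tower of fibrations with fibres $K(\F_p,j)$, whose $k$-invariants are all controlled by a linear sphere for the Sylow subgroup.

The closest earlier work is the programme announced by Grodal and Smith \cite{gs}, which studies $G$-spheres through complexes over $\Orb_p(G)$ and their dimension functions. In view of that announcement we claim no priority for the invariants, the case of $p$-groups, the injectivity in Theorem \ref{thm:main}, or the passage to finite-dimensional models. We prove these statements because we know of no published proofs. Our contribution is the determination of the image. The best previous results allow an unspecified multiple. Okay and Yal\c{c}\i n \cite{oy} construct the dimension function and prove the Borel--Smith conditions for a sufficiently high join power of $X$. Reeh and Yal\c{c}\i n \cite{ry} realise $Nf$ for some $N\geq1$, and do so by a finite complex.

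\section{Preliminaries}

Homology and cohomology have coefficients in $\F_p$ unless others are indicated. A \emph{character} is a homomorphism to $\F_p^\times$, also viewed as a one-dimensional module. Degrees of self-maps of spheres are taken in $\F_p$, except in Section \ref{sec:localisation}. The identity of the empty sphere has degree $1$. We write $W_G(Q)=N_G(Q)/Q$.

A \emph{$G$-space} is an object of $\Fun(BG,\cS)$, and $H_G^*(B,A)$ is the relative Borel cohomology of a map $A\to B$. A \emph{$G$-complex} is a $G$-CW complex whose isotropy groups are $p$-groups. A space is \emph{$p$-finite} if it has finitely many components, each with finitely many nontrivial homotopy groups, all of them finite $p$-groups. We take the following results as input.

\begin{enumerate}
\item For a $p$-group $P$ and a finite-dimensional $P$-complex $K$, the map $(K^P)_p\to (K_p)^{hP}$ is an equivalence. This is the generalised Sullivan conjecture \cite{carlsson}, \cite{lannes}.
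\item Let $H^*(K)$ be finite-dimensional. Then $K_p=\lim K_s$ for a functorial tower of $p$-finite spaces with $\colim H^*(K_s)=H^*(K)$. If $K$ is connected, any tower of connected $p$-finite spaces under $K$ with this cohomological property has limit $K_p$ \cite[III.6]{bk}.
\item Let $C$ have order $p$. Let $\Fix$ be Lannes' functor from unstable $H^*(BC)$-modules to unstable modules, left adjoint to $H^*(BC)\otimes-$. For a $p$-finite $C$-space $Y$, the space $Y^{hC}$ is $p$-finite and $\Fix H^*_C(Y)\cong H^*(Y^{hC})$ \cite{lannes}, \cite{morel}. If $M$ is finitely generated over $H^*(BC)$, the unit $M\to H^*(BC)\otimes\Fix M$ becomes an isomorphism after inverting the polynomial generator of $H^*(BC)$ \cite{dw}.
\item Every monotone Borel--Smith function on a $p$-group has the form $Q\mapsto\dim V^Q$ for a real representation $V$ \cite{dh}, \cite[III.5]{td}.
\end{enumerate}

We first deduce the form of Smith theory that we need, taking care to include spheres of low dimension.

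\begin{lemma}
\label{lem:tower}
Let $\{Y_s\}$ be a tower of $p$-finite spaces such that $\colim H^*(Y_s)$ has total dimension $0$ or $2$. Then $Y=\lim Y_s$ is a $p$-complete sphere, and $\colim H^*(Y_s)\to H^*(Y)$ is an isomorphism.
\end{lemma}
\begin{proof}
If the colimit vanishes, some $Y_s$ is empty. Otherwise it has a basis in degrees $0$ and $r$. If $r=0$, then $\lim\pi_0Y_s$ has two elements, and both towers of components have contractible limit by (2).

If $r>0$, then $\lim\pi_0Y_s$ is a point, so we may take the $Y_s$ pointed and connected. The Hurewicz theorem for towers identifies $\colim H^r(Y_s)$ with the continuous homomorphisms from $\lim\pi_rY_s=\pi_rY$ to $\F_p$. Hence some map $S^r\to Y$ detects the generator, and (2) applies.
\end{proof}

Let $P$ be a $p$-group and $X$ a $P$-sphere of dimension $n-1$. Then $H^*_P(\pt,X)$ is free over $H^*(BP)$ on a Thom class $U_X$ of degree $n$. A map $Y\to X$ of $P$-spheres pulls $U_X$ back to a multiple of $U_Y$. We call the coefficient the \emph{Euler class} of the map. It is defined up to a nonzero scalar and is multiplicative under composition.

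\begin{lemma}
\label{lem:smith}
Let $C$ have order $p$ and let $X$ be a $C$-sphere. Then $X^{hC}$ is a $p$-complete sphere, and the Euler class of $X^{hC}\to X$ is not nilpotent. A map between $C$-spheres of equal dimension is an equivalence if it is one on homotopy fixed points.
\end{lemma}
\begin{proof}
The Euler class of $\emptyset\to X$ is either zero or a unit in $\widehat H^*(C)$. Indeed, the only other homogeneous classes have odd degree with $p$ odd, and in that case $U_X^2=0$ forces the Euler class to vanish. By the Gysin sequence, the localisation of $H^*_C(X)$ is therefore free of rank $0$ or $2$.

By (3), $\Fix H_C^*(X)=\colim H^*(X_s^{hC})$ has dimension $0$ or $2$. Lemma \ref{lem:tower} shows that $X^{hC}$ is a sphere with this cohomology. Using (3) again, $H^*_C(\pt,X)\to H^*_C(\pt,X^{hC})$ is an isomorphism after localisation, so the Euler class is not nilpotent.

Finally, a map $X\to X'$ which vanishes on reduced homology kills $U_{X'}$. If it were an equivalence on homotopy fixed points, the Euler class of $X'^{hC}\to X'$ would be zero.
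\end{proof}

By induction along a subnormal series, $X^{hQ}$ is a $p$-complete sphere for every $G$-sphere $X$ and $p$-subgroup $Q$. So $f_X$ is defined. The next argument is the Euler class proof of the classical relations, cf.\ \cite{oy}.

\begin{proposition}
\label{prop:borelsmith}
The function $f=f_X$ is a monotone Borel--Smith function.
\end{proposition}
\begin{proof}
Replacing $X$ by $X^{hQ}$, we may take $Q=e$ in each condition. For $C$ of order $p$, the Euler class of $X^{hC}\to X$ is a non-nilpotent class of degree $f(e)-f(C)$. This degree is therefore nonnegative, and even if $p$ is odd. If $C$ lies in a cyclic group of order $4$ or a quaternion group of order $8$, the class is restricted from that group. Its degree is then divisible by $2$ or $4$, respectively.

Let $E=C_p\times C_p$, with subgroups $C^i$ of order $p$, and let $x_i$ be the polynomial generator inflated from $E/C^i$. Let $c$ be the Euler class of $X^{hE}\to X$ modulo nilpotents. Factor the map through $X^{hC^i}$. By Lemma \ref{lem:smith}, $c$ is a power of $x_i$ of degree $f(C^i)-f(E)$ times a polynomial not divisible by $x_i$. The total Steenrod power multiplies each Thom class by a class with constant term $1$, so the ideal $(c)$ is closed under Steenrod powers. By Serre's theorem \cite{serre}, its zero set is a union of subspaces defined over $\F_p$. Hence $c$ has no irreducible factors besides the $x_i$, and comparing degrees gives the remaining relation.
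\end{proof}

\section{Isotropy separation for spheres}

A \emph{family} is a set of $p$-subgroups closed under conjugation and passage to subgroups. For a $G$-complex $X$ and $H\subseteq G$, the \emph{singular set} $\sigma_HX$ is the subcomplex of points with nontrivial stabiliser in $H$.

\begin{definition}
A \emph{sphere away from a family $\cF$} is a $G$-complex $X$ without isotropy in $\cF$, such that $X^Q$ is a $p$-complete sphere and $X^R\to (X^Q)^{hR/Q}$ is an equivalence for all $p$-subgroups $Q\trianglelefteq R$ outside $\cF$. We write $w_Q$ for the character of $N_G(Q)$ on $\widetilde H_*(X^Q)$.
\end{definition}

Spheres away from the empty family are the same as $G$-spheres: to a $G$-sphere $X$ we associate a CW approximation of $\Map(EG,X)$ with respect to the $p$-subgroups. From now on we use this model, so that $X^Q\simeq X^{hQ}$.

Similarly, let $Y$ be a sphere away from $\{e\}$. Any $G$-space $Z$ under $Y$ can be modelled by attaching free cells to $Y$. The result is a $G$-sphere with singular set $Y$ precisely when $Z$ is a $p$-complete sphere and $Y^R\to Z^{hR}$ is an equivalence for all $p$-subgroups $R\neq e$. We then call $Z$ an \emph{extension} of $Y$. Every step of our inductions reduces to this situation.

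\begin{lemma}
\label{lem:separation}
Let $Q$ be a minimal $p$-subgroup outside $\cF$, let $\cF'$ be obtained from $\cF$ by adding its conjugates, and put $W=W_G(Q)$. Let $Y$ be a sphere away from $\cF'$. Then the $W$-complex $Y^Q$ is a sphere away from $\{e\}$. Its extensions $Z$ correspond to the spheres $X$ away from $\cF$ obtained from $Y$ by attaching cells of type $G/Q$, with $X^Q=Z$. Extending a $G$-map $Y\to K$ over $X$ is the same as extending the $W$-map $Y^Q\to K^Q$ over $Z$.
\end{lemma}
\begin{proof}
The stabiliser $R$ of a point of $Y^Q$ is a $p$-group properly containing $Q$, so its stabiliser $N_R(Q)/Q$ in $W$ is a nontrivial $p$-group. Attaching cells of type $G/Q$ to $Y$ is the same as attaching free $W$-cells to $Y^Q$, and it does not change the fixed points of groups outside $\cF'$. The only new conditions concern the pairs $Q\trianglelefteq R$, and they say that $Z$ is an extension. The claim about maps holds cell by cell.
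\end{proof}

For $p$-groups, everything is linear.

\begin{proposition}
\label{prop:pgroups}
Let $P$ be a $p$-group and $V$ a real representation with dimension function $f$.
\begin{enumerate}
\item Every $P$-sphere $X$ with $f_X=f$ receives a $P$-map $S(V)\to X$ which is a $p$-completion on all fixed point sets.
\item For such $X$, the complex $C_*(X,\sigma_PX)$ is quasi-isomorphic to a complex of finitely generated free $\F_pP$-modules in degrees $0,\dots,f(e)-1$.
\item Every sphere $Y$ away from $\{e\}$ with dimensions given by $f$ has an extension with dimension function $f$.
\end{enumerate}
In particular, $P$-spheres are classified by monotone Borel--Smith functions.
\end{proposition}
\begin{proof}
Start with a completion map $S(V^P)\to X^P$. A cell of $S(V)$ of type $P/Q$ has dimension at most $f(Q)-1$, and $X^Q$ is $(f(Q)-2)$-connected. So the map extends over $S(V)$. We show by downward induction that each $S(V^Q)_p\to X^Q$ is an equivalence. For $Q\neq P$, choose $R$ containing $Q$ with index $p$. By the Sullivan conjecture, the map induced on homotopy $R/Q$-fixed points is $S(V^R)_p\to X^R$, so Lemma \ref{lem:smith} applies. This proves (1). By Mayer--Vietoris, $\sigma_PS(V)\to\sigma_PX$ is then a mod $p$ equivalence, which gives (2).

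For (3), the same argument gives a map $\sigma_PS(V)\to Y$ which is a $p$-completion on the fixed points of nontrivial subgroups. The map from $S(V)$ to the homotopy pushout $S(V)\cup_{\sigma_PS(V)}Y$ is a mod $p$ equivalence. The $p$-completion of this pushout is an extension of $Y$, again by the Sullivan conjecture.
\end{proof}

We can now explain the meaning of $\delta_P$.

\begin{lemma}
\label{lem:delta}
Let $X$ be a $P$-sphere and $\alpha$ an automorphism of $P$ preserving $f_X$. There is an equivalence $\phi\colon X\to\alpha^*X$, and every such equivalence satisfies
\[
\deg\phi=\delta_P(\alpha)\deg\phi^P.
\]
If $Q\trianglelefteq P$ is $\alpha$-invariant, then $\delta_P(\alpha)=\delta_Q(\alpha)\,\delta_{P/Q}(\alpha)$, where $\delta_{P/Q}$ is formed using the function $R/Q\mapsto f_X(R)$.
\end{lemma}
\begin{proof}
Existence follows from Proposition \ref{prop:pgroups}, and the formulas are empty for $p=2$. For odd $p$, the linear model shows that $e_{P_i}$ is the Euler class of the map $X^{P_i}\to X^{P_{i+1}}$ of $P_i/P_{i+1}$-spheres. Here we identify $x_H$ with its Bockstein. Naturality of Thom classes gives
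\[
\deg(\phi^{P_{i+1}})\,e_{P_i}=\deg(\phi^{P_i})\,\alpha^*e_{P_i}.
\]
Multiplying the resulting scalars over all $i$ proves the first formula. The second follows by applying the first to $\phi$ over $P$, to $\phi$ over $Q$, and to $\phi^Q$ over $P/Q$.
\end{proof}

Taking $\phi$ to be the action of an element of $N_G(P)$, we see that every $G$-sphere satisfies
\begin{equation}
\label{eq:orientations}
w_X=\delta_P\cdot w_P\quad\text{on } N_G(P).
\end{equation}
A self-equivalence of $S^{-1}$ has degree $1$, and one of $S^0$ has degree $\pm1$. Hence \eqref{eq:condition} is necessary, and so is its analogue at every other $p$-subgroup.

We will also use the Frattini argument: $G=O^{p'}(G)N_G(S)$, where $O^{p'}(G)$ is generated by the elements of $p$-power order. In particular, a character of $G$ is determined by its restriction to $N_G(S)$.

\section{Stable elements relative to the singular set}

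The obstructions to extending a map over the free cells of a $G$-complex $X$ lie in cohomology relative to $\sigma_GX$. This set is usually much larger than $\sigma_SX$, and it can have homology above the dimension of the sphere. The ordinary transfer for the pair $(X,\sigma_GX)$ therefore does not reduce the problem to Proposition \ref{prop:pgroups}. The following transfer does.

\begin{proposition}
\label{prop:transfer}
Let $X$ be a $G$-complex and $\chi$ a character of $G$. The groups
\[
h^*(H)=H^*_H(X,\sigma_HX;\chi),\qquad H\subseteq G,
\]
admit natural transfers which satisfy the double coset formula and $\tr_K^H\res^H_K=[H:K]$. Consequently, $h^*(G)\to h^*(S)$ is injective. Its image consists of the \emph{stable} elements, that is, those $x$ for which $x$ and $gx$ have the same restriction to $S\cap gSg^{-1}$ for all $g\in G$.
\end{proposition}
\begin{proof}
Since $H$ acts freely outside $\sigma_HX$, the group $h^*(H)$ is the cohomology of the complex $D_H$ of $H$-invariant cellular cochains with values in $\chi$ which vanish on $\sigma_HX$. The complexes $D_H$ are closed under restriction and conjugation. We check that they are closed under the usual transfer of invariant cochains.

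Let $K\subseteq H$ and $c\in D_K$. Let $\tau$ be a cell whose stabiliser $R$ in $H$ is nontrivial. We have
\[
(\tr_K^Hc)(\tau)=\sum_{hK\in H/K}\chi(h)\,c(h^{-1}\tau).
\]
As $R$ is a $p$-group, $\chi$ is trivial on $R$, and so the summand is constant on $R$-orbits in $H/K$. The orbits with more than one element contribute multiples of $p$. If $hK$ is fixed by $R$, then $h^{-1}Rh\subseteq K$ fixes $h^{-1}\tau$, so $c(h^{-1}\tau)=0$. Thus $\tr_K^Hc\in D_H$.

Both formulas hold for invariant cochains, hence for $h^*$. They show that $\tr_S^G\res_S^G$ is multiplication by the unit $[G:S]$, and that so is $\res_S^G\tr_S^G$ on stable elements.
\end{proof}

\begin{remark}
The complex $D_H$ is the image of the norm of $H$, so $h^*$ is Bredon cohomology with coefficients in one of the simple Mackey functors of Th\'evenaz and Webb \cite{tw}. The idea of using Mackey structures to remove obstructions over an orbit category appears in the work of Jackowski and McClure \cite{jm}.
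\end{remark}

\begin{corollary}
\label{cor:vanishing}
Let $X$ be a $G$-sphere of dimension $m$. Let $\pi$ be a finitely generated $\Z_pG$-module such that all composition factors of $\pi/p$ are characters. Then $H^j_G(X,\sigma_GX;\pi)=0$ for $j>m$.
\end{corollary}
\begin{proof}
For a character, this follows from Propositions \ref{prop:transfer} and \ref{prop:pgroups}(2). Long exact sequences give the claim for each $\pi/p^k$. They also show that the tower $H^m_G(X,\sigma_GX;\pi/p^k)$ has surjective transition maps. Now apply the Milnor sequence.
\end{proof}

\begin{lemma}
\label{lem:extendmaps}
Assume that $p$ divides $|G|$, and let $X,X'$ be $G$-spheres of the same dimension $m$. Then every $G$-map $\sigma_GX\to X'$ extends over $X$.
\end{lemma}
\begin{proof}
There is nothing to prove for $m=-1$. For $m\geq1$ the space $X'$ is simple, and the obstructions lie in $H_G^{t+1}(X,\sigma_GX;\pi_tX')$ with $t\geq m$. The group $G$ acts on $\pi_tX'$ through a finite subgroup of $\pi_0\Aut(X')=\Z_p^\times$. The simple modules over $\F_p$ of such a group are one-dimensional, so Corollary \ref{cor:vanishing} applies.

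Let $m=0$. If $p=2$, then $X'$ is an $\F_2$-torsor, and the obstruction lies in $H^1_G(X,\sigma_GX;\F_2)=0$. If $p$ is odd, then $O^{p'}(G)$ acts trivially on $\pi_0X$ and $\pi_0X'$, and all the inclusions $X^R\to X$ are equivalences. The $N_G(S)$-map $\pi_0X\cong\pi_0X^S\to\pi_0X'$ is therefore a $G$-map. It agrees with the given map on $\sigma_GX$, since each component of $\sigma_GX$ meets a translate of $X^S$.
\end{proof}

\section{Dimension functions}

We now come to the main step, which shows that a single character is the only obstruction to gluing in the free part of a sphere.

\begin{theorem}
\label{thm:gluing}
Assume that $p$ divides $|G|$. Let $f$ be a monotone Borel--Smith function, and let $Y$ be a sphere away from $\{e\}$ with dimensions given by $f$. Then $Y$ has an extension with dimension function $f$ if and only if the character $\delta_Sw_S$ of $N_G(S)$ extends to a character $w$ of $G$. In that case, the extension has orientation character $w$.
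\end{theorem}

Necessity and the last assertion follow from \eqref{eq:orientations} and the Frattini argument. So suppose that $w$ is given, and put $m=f(e)-1$. If $m=-1$, then $Y$ is empty and is its own extension. We assume $m\geq 0$.

By Proposition \ref{prop:pgroups}(3), there is an $S$-sphere $T$ of dimension $m$ with $\sigma_ST=\sigma_SY$. Part (2) of the same proposition gives
\begin{equation}
\label{eq:localvanishing}
H^j_R(T,\sigma_RY)=0\qquad\text{for } j>m \text{ and } R\subse、teq S.
\end{equation}
It suffices to construct a $G$-space $Z$ under $Y$ and an $S$-equivalence $T\to Z$ under $\sigma_SY$. Then $Y^R\to Z^{hR}$ is an equivalence for $e\neq R\subseteq S$, and hence for all nontrivial $p$-subgroups.

We will repeatedly use the following construction. Let $Z$ be a $G$-space under $Y$. A class $\kappa\in H^j_G(Z,Y;\chi)$ is represented by a $G$-map $Z\to K(\chi,j)$ together with a nullhomotopy on $Y$. Its fibre $Z(\kappa)$ is thus a $G$-space under $Y$, and $\kappa$ pulls back to zero in $H^j_G(Z(\kappa),Y;\chi)$. If $j>m$, then by \eqref{eq:localvanishing} every $S$-map $T\to Z$ under $\sigma_SY$ lifts to $Z(\kappa)$ under $\sigma_SY$. Note also that Proposition \ref{prop:transfer} applies to the groups $H_H^*(Z,\sigma_HY;\chi)$, since $Z$ can be modelled by attaching free cells to $Y$.

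\begin{lemma}
\label{lem:firststage}
There are a torsor $Z_0$ for $K(w,m)$ in $G$-spaces, a $G$-map $Y\to Z_0$, and an $S$-map $T\to Z_0$ under $\sigma_SY$ which is injective on $\widetilde H_m$.
\end{lemma}
\begin{proof}
Put $A(H)=H_H^{m+1}(\pt,\sigma_HY;w)$, and let $u\in A(S)$ be the image of the Thom class $U_T$. For $R\subseteq S$, the exact sequence of the triple $(\pt,T,\sigma_RY)$ and \eqref{eq:localvanishing} show that $A(R)$ is spanned by $\res^S_Ru$.

We claim that $u$ is fixed by each $g\in N_G(S)$. Let $\alpha$ be conjugation by $g$. By Lemma \ref{lem:extendmaps} for the group $S$, the action of $g$ on $\sigma_SY$ extends to an $S$-map $\phi\colon T\to\alpha^*T$. This is an equivalence by Lemma \ref{lem:smith}, and by Lemma \ref{lem:delta} its degree is $\delta_S(g)w_S(g)=w(g)$. With untwisted coefficients, pullback along $\phi$ therefore multiplies $U_T$, and hence $u$, by $w(g)$. This says that $u$ is invariant with coefficients in $w$.

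Now expand $\res_S^G\tr_S^Gu$ by the double coset formula. The term for $SgS$ is the transfer of an element of $A(R)$, where $R=S\cap gSg^{-1}$. It is thus a multiple of $\tr^S_R\res_R^Su=[S:R]u$, and vanishes unless $g\in N_G(S)$. We obtain
\[
\res_S^G\tr_S^Gu=[N_G(S):S]\,u.
\]
So $u$ extends to a class $\tilde u\in A(G)$. Let $Z_0=\pt(\tilde u)$.

Over $S$, the class $\tilde u$ comes from $U_T$. Hence the nullhomotopy on $\sigma_SY$ extends to one on $T$ which represents $U_T$. The resulting map $T\to Z_0$ nonequivariantly represents a generator of $H^{m+1}(\pt,T)\cong\widetilde H^m(T)$.
\end{proof}

This already settles the case $m=0$, where $Z_0$ is an affine line over $\F_p$. For $p=2$, take $Z=Z_0$. For odd $p$, the function $f$ is constant, so $T\simeq Y^S$. Then $S$ fixes two points of $Z_0$, and therefore $O^{p'}(G)$ acts trivially on $Z_0$. The two-element image $Z$ of $Y^S$ is invariant under $N_G(S)$, and hence under $G$. It contains the image of $Y$, since every component of $Y$ meets a translate of $Y^S$. Thus $Z$ is as required.

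Assume from now on that $m\geq1$.

\begin{definition}
An \emph{approximation} is a $p$-finite $G$-space $Z$ under $Y$, together with an $S$-map $T\to Z$ under $\sigma_SY$, such that $H^j(Z)\to H^j(T)$ is an isomorphism for $j\leq m$, and all composition factors of the $G$-modules $H^j(Z)$ are characters.
\end{definition}

The group $G$ acts on $H^*(K(\chi,j))$ through $\F_p^\times$, so this is a sum of characters. In particular, $Z_0$ is an approximation. The next lemma produces the further $k$-invariants.

\begin{lemma}
\label{lem:kinvariants}
Let $\{Z_i\}$ be a tower of approximations, compatible with the maps from $Y$ and $T$, and put $M^*=\colim H^*(Z_i)$. Suppose that $j>m$ and that $M^k=0$ for $m<k<j$. Then for each character $\chi$, the forgetful map
\[
\colim_i H^j_G(Z_i,Y;\chi)\to (M^j\otimes\chi)^G
\]
is an isomorphism.
\end{lemma}
\begin{proof}
The group $\colim H^k(Z_i,T)$ is zero for $k<j$ and is $M^j$ for $k=j$. For $R\subseteq S$, the Serre spectral sequence therefore shows that the composite
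\[
\colim_i H_R^j(Z_i,T;\chi)\to\colim_i H_R^j(Z_i,\sigma_RY;\chi)\to (M^j\otimes\chi)^R
\]
is an isomorphism. The first map is surjective by \eqref{eq:localvanishing}, so the second is an isomorphism.

The second map does not involve $T$, and commutes with restriction and with conjugation by elements of $G$. It thus identifies the stable elements for $R=S$ with $(M^j\otimes\chi)^G$. Stable elements commute with filtered colimits, so the claim follows from Proposition \ref{prop:transfer}.
\end{proof}

\begin{lemma}
\label{lem:step}
If $Z$ is an approximation and $\kappa\in H^j_G(Z,Y;\chi)$ is nonzero, with $j>m$, then $Z(\kappa)$ is an approximation.
\end{lemma}
\begin{proof}
We have seen that the map from $T$ lifts. The map $Z(\kappa)\to Z$ is a principal fibration with connected fibre $K(\chi,j-1)$, so $Z(\kappa)$ is $p$-finite. Its Serre spectral sequence is $G$-equivariant and starts with $H^*(Z)\otimes H^*(K(\chi,j-1))$. This gives the condition on composition factors.

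If $j>m+1$, the cohomology in degrees at most $m$ is unchanged. If $j=m+1$, Lemma \ref{lem:kinvariants} for the constant tower shows that $\kappa$ has nonzero image in $H^{m+1}(Z)$. The fundamental class of the fibre transgresses to this image, so again the cohomology in degrees at most $m$ is unchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gluing}]
For an approximation $Z$, each group $H^j_G(Z,Y;\chi)$ embeds in the finite group $H^j_S(Z,\sigma_SY)$. So only countably many classes occur, as $j$ and $\chi$ vary. Starting from $Z_0$, we build a tower by a diagonal enumeration of the classes of degree greater than $m$ at all stages. When a class is reached, we pull it back to the current stage $Z_i$. If the pullback $\kappa$ is nonzero, we set $Z_{i+1}=Z_i(\kappa)$, and otherwise we set $Z_{i+1}=Z_i$. By Lemma \ref{lem:step} this is a tower of approximations, and by construction
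\[
\colim_i H^j_G(Z_i,Y;\chi)=0\qquad\text{for all } j>m \text{ and all } \chi.
\]

Suppose that $M^j\neq0$ for some $j>m$, and take $j$ minimal. The module $M^j$ is a union of finite submodules whose composition factors are characters. Hence $(M^j\otimes\chi)^G\neq0$ for some $\chi$, which contradicts Lemma \ref{lem:kinvariants}.

Thus $M^*\to H^*(T)$ is an isomorphism. By Lemma \ref{lem:tower}, $Z=\lim Z_i$ is a $p$-complete sphere and $T\to Z$ is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:borelsmith} and \eqref{eq:orientations} show that the conditions are necessary. For existence and uniqueness we argue by downward induction over families.

At the first step, we need actions of $W_G(S)$ on $S_p^{f(S)-1}$. This group has order prime to $p$, and the higher homotopy groups of $B\Aut(S_p^{f(S)-1})$ are $\Z_p$-modules. So such actions are classified by homomorphisms to $\pi_0\Aut(S_p^{f(S)-1})$. This group is trivial, $\{\pm1\}$ or $\Z_p^\times$, according as $f(S)$ is $0$, $1$ or at least $2$. Hence the action is determined by its character $w_S$, and \eqref{eq:condition} says precisely that $w_S=w\delta_S^{-1}$ occurs.

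Given $(f,w)$, we construct spheres away from smaller and smaller families, with dimensions $f$ and with $w_P=w\delta_P^{-1}$ for all $P$ outside the family. Let $Y$ be such a sphere, and let $Q$ be the next subgroup, as in Lemma \ref{lem:separation}. Since $Q$ is not a Sylow subgroup, $W_G(Q)$ has a nontrivial Sylow subgroup $P/Q$. On $N_G(P)\cap N_G(Q)$, Lemma \ref{lem:delta} gives
\[
\delta_{P/Q}\,w_P=\delta_{P/Q}\,\delta_P^{-1}\,w=w\,\delta_Q^{-1}.
\]
The right hand side is a character of all of $W_G(Q)$. By Theorem \ref{thm:gluing}, $Y^Q$ has an extension of dimension $f(Q)-1$ with this orientation character. The induction ends at $Q=e$ with a $G$-sphere realising $(f,w)$.

If $X$ and $X'$ have the same invariants, then $X^S\simeq X'^S$ as $W_G(S)$-spaces, by \eqref{eq:orientations} and the first step. Lemmas \ref{lem:separation} and \ref{lem:extendmaps} extend this equivalence to a $G$-map $X\to X'$. It is an equivalence by repeated use of Lemma \ref{lem:smith}.
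\end{proof}

\begin{remark}
Let $V$ be a complex representation of $S$ whose character is constant on $G$-conjugate elements. Taking $\phi$ unitary in Lemma \ref{lem:delta} shows that $\delta_S=1$. So $S(V)_p$ itself extends to a $G$-sphere, with no need to add summands or take multiples.
\end{remark}

\section{Localisation}
\label{sec:localisation}

In this section, we pass from $p$-complete spheres to ordinary ones, and then to finite-dimensional complexes. Given $w\colon G\to\{\pm1\}$, a \emph{$w$-orientation} of a homotopy action on $S^{n-1}$ is an equivariant isomorphism $\pi_{n-1}\cong\Z(w)$. For $S_p^{n-1}$ we use $\Z_p(w)$ instead.

\begin{lemma}
\label{lem:arithmetic}
For $n\geq2$, completion identifies the set of equivalence classes of $w$-oriented actions on $S^{n-1}$ with the product over all $p$ of the corresponding sets for $S_p^{n-1}$.
\end{lemma}
\begin{proof}
A $w$-oriented action is a section of a fibration over $BG$ with fibre $B=B\Aut_1(S^{n-1})$, where $\Aut_1$ denotes the identity component. This space is simply connected and of finite type, and $B_p\simeq B\Aut_1(S_p^{n-1})$. The fibre of $B\to\prod_pB_p$ is connected, and its homotopy groups $\pi_{i+1}(B)\otimes\widehat\Z/\Z$ are rational vector spaces. Since $G$ is finite, the induced map of section spaces has nonempty connected fibres.
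\end{proof}

The next lemma limits the choice of orientations.

\begin{lemma}
\label{lem:degrees}
Let $X$ be a $G$-sphere of dimension $m\geq1$. Every $d\in\Z_p^\times$ with $d\equiv1$ modulo $|S|$ is the degree of an equivariant self-equivalence of $X$.
\end{lemma}
\begin{proof}
Choose $Q$ maximal with $f_X(Q)=m+1$. Then $X^Q\to X$ is an equivalence by Lemma \ref{lem:smith}. It suffices to find a $W_G(Q)$-self-map of $X^Q$ of degree $d$ which is the identity on the singular set. Such a map extends by the identity over the cells whose isotropy is not subconjugate to $Q$, and then over $X$ by Lemmas \ref{lem:separation} and \ref{lem:extendmaps}. So we may assume $Q=e$. Then $S$ acts freely on the top cells of a linear model $S(V)$.

Put $\pi=\pi_mX$. By obstruction theory and Corollary \ref{cor:vanishing}, we can realise the degree $1+c$ for any $c$ in the image of
\[
H^m_G(X,\sigma_GX;\pi)\to H^m_S(X,\sigma_SX;\pi)\to H^m(X;\pi)=\Z_p.
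\]
Evaluating invariant cochains on the fundamental cycle of $S(V)$, we see that the second map is $|S|\,\varepsilon$ for a homomorphism $\varepsilon$ to $\Z_p$. We need a class from $G$ on which $\varepsilon$ is a unit. The cohomology in degree $m+1$ vanishes, so we can check this with coefficients in $\pi/p$.

Let $x\in H^m(X;\pi/p)$ be a generator. On $S(V)$ it is represented by a cochain supported on one top cell, so $\varepsilon(\tr_e^Sx)\neq0$. Since $x$ is $G$-invariant, $\tr_e^Gx$ restricts to $[G:S]\tr_e^Sx$, and is the required class.
\end{proof}

Finite-dimensional models are obtained by attaching cells in the manner of \cite{swan}.

\begin{proposition}
\label{prop:finitedimensional}
\leavevmode
\begin{enumerate}
\item Let $X$ be a $G$-sphere, and let $X'\to X$ be a map of $G$-complexes which is a mod $p$ equivalence on all fixed point sets. Then there is a map $K\to X'$ with the same property, where $K$ is a finite-dimensional $G$-complex.
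\item For $n\geq3$, every homotopy action on $S^{n-1}$ is equivalent to a finite-dimensional $G$-CW complex with isotropy groups of prime power order.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1), we use downward induction and pass to Weyl groups. So assume given a finite-dimensional $K_0\to X'$ which is a mod $p$ equivalence on the fixed points of nontrivial subgroups. For large $N$, attach free cells to obtain an $N$-dimensional complex $K_1$ and an $N$-connected map $K_1\to X'$. The only relative homology is then $M=H_{N+1}(X',K_1)$.

The complex $C_*(K_1,\sigma_SK_1)$ is bounded and free over $\F_pS$. By Proposition \ref{prop:pgroups}(2), the same holds up to quasi-isomorphism for $C_*(X',\sigma_SK_1)\simeq C_*(X,\sigma_SX)$. Thus $M$ has finite projective dimension over $\F_pS$, and is therefore projective over $\F_pG$. By the Eilenberg swindle, we can make $M$ free by attaching trivial free $N$-cells. The relative Hurewicz theorem then lets us kill a basis by free $(N+1)$-cells. If $X'$ has two components, we do this for one component in each orbit, over its stabiliser.

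For (2), let $X$ be the action. For each $p$, the fibre of $X\to X_p$ is connected and nilpotent, with uniquely $p$-divisible homotopy groups. The same then holds for the fibres of $X^{hQ}\to (X_p)^{hQ}$ when $Q$ is a $p$-group, so these maps are mod $p$ equivalences. Part (1) thus applies to a CW approximation of $\Map(EG,X)$ with respect to the $p$-subgroups, and gives a complex $K(p)$.

Let $K_0$ be the disjoint union of the $\sigma_GK(p)$ for $p$ dividing $|G|$, and form $K_1$ as before. The module $M=H_{N+1}(X,K_1;\Z)\cong H_N(K_1;\Z)$ is free abelian. The preceding argument shows that $M/p$ is projective over $\F_pG$ for each $p$. So $M$ is cohomologically trivial, and hence projective over $\Z G$ \cite[VI.8]{brown}. Killing it as above gives a simply connected complex with a homology equivalence to $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
Statements (1) and (2) are equivalent by Proposition \ref{prop:finitedimensional}(2). Indeed, $K^Q$ is a mod $p$ homology sphere by classical Smith theory, and it has the same dimension as $(K_p)^{hQ}$ by the Sullivan conjecture and Lemma \ref{lem:tower}.

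The action of $G$ on $\pi_{n-1}$ of a $G$-sphere is through the torsion of $\Z_p^\times$. For odd $p$ it is determined by its reduction modulo $p$. For $p=2$ it is determined by the elements of $2$-power order. By Proposition \ref{prop:pgroups}, such an element $g$ acts by $\det(g|V)=(-1)^{n-f(\langle g\rangle)}$. So Theorem \ref{thm:main} and Lemma \ref{lem:arithmetic} show that (1) and (3) are equivalent.

They also show that $\widehat\Z^\times$ acts transitively on the $w$-oriented actions with dimension function $f$, by rescaling the $p$-adic orientations. By Lemma \ref{lem:degrees}, this action factors through $(\Z/|G|)^\times$. Forgetting the orientation divides out by $\{\pm1\}$.
\end{proof}

\section{Applications}

\subsection{Complexes over the orbit category}

We prove the positive statements of Theorem \ref{thm:perfect}. A $G$-sphere $X$ gives a complex $G/Q\mapsto C_*(X^Q)$ of $\F_p\Orb_p(G)$-modules. By Proposition \ref{prop:finitedimensional}(1), it is quasi-isomorphic to a bounded complex of projectives. Its homology is finite-dimensional, so it is perfect. Taking $X=S^0$ with trivial action shows that the constant module $\underline{\F}_p$ is perfect. Hence the reduced chains of $X$ are perfect too.

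By Theorem \ref{thm:main}, some $G$-sphere has dimension function $f+2$. Its reduced chains, shifted down by one, give the complex $C$. If $f(S)>0$, then $\underline{\F}_p\oplus\Sigma^{-1}C$ has homology in nonnegative degrees, and a projective model for it is the required augmented complex. If $p=2$, we take the chains on a $G$-sphere with dimension function $f$.

\subsection{The group $SU_3(3)$}

Let $G=SU_3(3)$ and $p=3$. This group is simple, and its Sylow $3$-subgroups are extraspecial of order $27$ and intersect trivially. With $Z$ the centre of $S$, the normaliser $N=S\rtimes\F_9^\times$ acts on $S/Z\cong\F_9$ by multiplication.

Let $V$ be the reduced regular representation of $S/Z$. Its dimension function takes the value $8$, $2$ or $0$ on $Q\subseteq S$, according as the image of $Q$ in $S/Z$ has order $1$, $3$ or $9$. Since $N$ controls fusion, this defines a monotone Borel--Smith function $f$ for $G$. Here $e_Z=1$, and up to a scalar
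\[
e_S=x^3y-xy^3,
\]
which transforms by the determinant. So $\delta_S$ is the norm $\F_9^\times\to\F_3^\times$. This is nontrivial, while $G$ has no nontrivial characters. By Theorem \ref{thm:main}, $f$ is not realised on $S^7_3$, although $f+1$ is realised on $S^8_3$.

To finish the proof of Theorem \ref{thm:perfect}, we check that the same obstruction applies to complexes. Suppose that an augmented complex realises $f$, and write $\widetilde C(Q)$ for the reduced complex at $G/Q$. The cone of $\widetilde C(Z)\to\widetilde C(e)$ is perfect over $\F_3Z$, as one checks on free modules. Both sides are $\F_3[7]$, so this map is a quasi-isomorphism, and $N$ acts trivially on their homology. Also $\widetilde C(S)\simeq\F_3[-1]$ has trivial action, since its homology is the target of the augmentation.

The map $\widetilde C(S)\to\widetilde C(Z)$ thus gives an $N$-invariant class $c\in H^8(S/Z)$. Its cone is built from modules induced from proper subgroups of $S/Z$. So $c$ becomes a unit after inverting $e_S$, and is not nilpotent. On each subgroup $R/Z$ of order $3$, the class $c$ vanishes. Indeed, it factors through $\widetilde C(S)\to\widetilde C(R)$, which is a map $\F_3[-1]\to\F_3[1]$ of complexes on which $R$ acts trivially. Modulo nilpotents, $c$ is therefore a nonzero scalar multiple of $e_S$. This contradicts its invariance.

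\subsection{The group $A_5$}

For $G=A_5$ the orientation character is trivial. Write $n=f(e)$ and
\[
a=f(C_2\times C_2),\qquad b=f(C_3),\qquad c=f(C_5).
\]
The Borel relation gives $f(C_2)=(n+2a)/3$, so $n-f(C_2)$ is automatically even. The normalisers of $C_3$ and $C_5$ act by inversion, on which $\delta$ is $(-1)^{(n-b)/2}$ and $(-1)^{(n-c)/2}$, respectively. Theorem \ref{thm:integral} becomes:

\begin{proposition}
For $n\geq3$, integers $0\leq a,b,c\leq n$ are realised by an action of $A_5$ on a finite-dimensional complex homotopy equivalent to $S^{n-1}$ if and only if:
\begin{enumerate}
\item $a\equiv n$ modulo $3$.
\item $b\equiv c\equiv n$ modulo $2$.
\item $n$ is divisible by $4$ if $b=0$ or $c=0$.
\end{enumerate}
\end{proposition}

For example, $(n,a,b,c)=(8,2,0,0)$ and $(12,0,0,0)$ are the restrictions to prime power subgroups of two of the exotic stable dimension functions listed in \cite{krause}. These restrictions are realised on $S^7$ and $S^{11}$.

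\subsection{Connected compact Lie groups}

Since Theorem \ref{thm:main} involves no multiples depending on the group, we can pass to unions of finite groups.

\begin{theorem}
Let $G$ be a connected compact Lie group. The dimension function identifies $[BG,B\Aut(S_p^{n-1})]$ with the set of monotone Borel--Smith functions $f$ on the finite $p$-subgroups of $G$ such that $f(e)=n$ and the character $\delta_Q$ of $N_G(Q)$ is trivial whenever $f(Q)=0$, and takes values in $\{\pm1\}$ whenever $f(Q)=1$.
\end{theorem}
\begin{proof}
Choose a prime $\ell\neq p$, and let $\Gamma$ be the group of $\overline{\F}_\ell$-points of the reductive group with the root datum of $G$. It is an increasing union of finite groups $\Gamma_k$, and there is a mod $p$ equivalence $B\Gamma\to BG$ \cite{fm}. For a finite $p$-group $Q$, the conjugacy classes of homomorphisms from $Q$ to $\Gamma$, and those to $G$, are both naturally identified with $[BQ,(BG)_p]$ \cite[Sections 6, 8 and 9]{blo}. So the stated sets of functions for $G$ and for $\Gamma$ agree.

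The group $\Gamma$ is generated by tori, which are divisible, so it has no nontrivial finite quotient. Its homomorphisms to $\pi_0\Aut(S_p^{n-1})$ are therefore trivial. As $B\Aut_1(S_p^{n-1})$ is $p$-complete, $G$ and $\Gamma$ have the same homotopy actions on $S_p^{n-1}$.

By Theorem \ref{thm:main} and \eqref{eq:orientations}, the stated functions correspond to compatible sequences of equivalence classes of $\Gamma_k$-spheres with trivial orientation character. Every such sequence comes from a $\Gamma$-sphere, since $B\Gamma=\colim B\Gamma_k$.

Finally, suppose that $\Gamma$-spheres $X$ and $X'$ are equivalent over each $\Gamma_k$. Using the functorial $p$-finite tower for $X'$, we have
\[
\Map(X,X')^{h\Gamma}=\lim_k\Map(X,X'_k)^{h\Gamma_k}.
\]
Each term has finitely many components. Those represented by $\Gamma_k$-equivalences $X\to X'$ thus form a tower of nonempty finite sets. An element of its limit lifts to a $\Gamma$-map $X\to X'$. This map is nonzero on reduced cohomology, and hence is an equivalence.
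\end{proof}

\begin{thebibliography}{99}

\bibitem{bauer} S.~Bauer, \emph{Dimension functions of homotopy representations for compact Lie groups}, Math. Ann. 280 (1988).

\bibitem{bk} A.~K. Bousfield and D.~M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem{blo} C.~Broto, R.~Levi and B.~Oliver, \emph{Discrete models for the $p$-local homotopy theory of compact Lie groups and $p$-compact groups}, Geom. Topol. 11 (2007).

\bibitem{brown} K.~S. Brown, \emph{Cohomology of groups}, Grad. Texts in Math. 87, Springer, 1982.

\bibitem{carlsson} G.~Carlsson, \emph{Equivariant stable homotopy and Sullivan's conjecture}, Invent. Math. 103 (1991).

\bibitem{td} T.~tom Dieck, \emph{Transformation groups}, de Gruyter, 1987.

\bibitem{tdp} T.~tom Dieck and T.~Petrie, \emph{Homotopy representations of finite groups}, Publ. Math. IH\'ES 56 (1982).

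\bibitem{dh} R.~M. Dotzel and G.~C. Hamrick, \emph{$p$-group actions on homology spheres}, Invent. Math. 62 (1981).

\bibitem{dw} W.~G. Dwyer and C.~W. Wilkerson, \emph{Smith theory and the functor $T$}, Comment. Math. Helv. 66 (1991).

\bibitem{fm} E.~M. Friedlander and G.~Mislin, \emph{Cohomology of classifying spaces of complex Lie groups and related discrete groups}, Comment. Math. Helv. 59 (1984).

\bibitem{gs} J.~Grodal and J.~H. Smith, \emph{Classification of homotopy $G$-actions on spheres}, announcement in Oberwolfach Reports.

\bibitem{hy} I.~Hambleton and E.~Yal\c{c}\i n, \emph{Equivariant CW-complexes homotopy equivalent to spheres: a survey}, arXiv:2605.02760.

\bibitem{jm} S.~Jackowski and J.~McClure, \emph{Homotopy decomposition of classifying spaces via elementary abelian subgroups}, Topology 31 (1992).

\bibitem{krause} A.~Krause, \emph{The Picard group in equivariant homotopy theory via stable module categories}, arXiv preprint, 2020.

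\bibitem{lannes} J.~Lannes, \emph{Sur les espaces fonctionnels dont la source est le classifiant d'un $p$-groupe ab\'elien \'el\'ementaire}, Publ. Math. IH\'ES 75 (1992).

\bibitem{miller} S.~K. Miller, \emph{The classification of endotrivial complexes}, Adv. Math. (2025).

\bibitem{morel} F.~Morel, \emph{Ensembles simpliciaux profinis et interpr\'etation g\'eom\'etrique du foncteur $T$}, Bull. Soc. Math. France 124 (1996).

\bibitem{oy} C.~Okay and E.~Yal\c{c}\i n, \emph{Dimension functions for spherical fibrations}, Algebr. Geom. Topol. 18 (2018), 3907--3941.

\bibitem{ry} S.~P. Reeh and E.~Yal\c{c}\i n, \emph{Representation rings for fusion systems and dimension functions}, Math. Z. 288 (2018).

\bibitem{serre} J.-P. Serre, \emph{Sur la dimension cohomologique des groupes profinis}, Topology 3 (1965).

\bibitem{swan} R.~G. Swan, \emph{Periodic resolutions for finite groups}, Ann. of Math. 72 (1960).

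\bibitem{tw} J.~Th\'evenaz and P.~J. Webb, \emph{Simple Mackey functors}, Rend. Circ. Mat. Palermo (2) Suppl. 23 (1990).

\end{thebibliography}

\end{document}
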